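\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\core}{\operatorname{core}}
\newcommand{\wrd}[1]{\langle #1\rangle}
\newcommand{\st}[2]{\par\medskip\noindent{\bf #1.} {\it #2}\par\medskip}
\newcommand{\rem}[1]{\par\medskip\noindent{\bf #1.} }
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\epf}{\hfill\rule{3mm}{3mm}\par\medskip}
\newcommand{\step}[1]{\par\smallskip\noindent{\bfseries\itshape #1} }

\begin{document}

\begin{flushleft}
\LARGE\bf Where $\OO$-Operators Give Out: Four-Step Nilpotent Lie Algebras with No Affine Structure
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
A Lie algebra is the image of an $\OO$-operator exactly when its bracket is the commutator of a quasiassociative (left-symmetric) multiplication, or, over the reals, when its Lie group has a left-invariant affine structure. Scheuneman showed in 1974 that every three-step nilpotent Lie algebra has this property. The counterexamples to Milnor's conjecture due to Benoist, Burde and Grunewald have nilpotency class at least nine, and the case of class four has remained open. We prove that the property fails in class four, so that Scheuneman's theorem is sharp. In particular, there is a finitely generated torsion-free nilpotent group of class four which is not the fundamental group of any compact complete affine manifold.
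\end{abstract}

\centerline{\bf Contents}
\begin{enumerate}
\item[\S~1.] From classical $r$-matrices to $\OO$-operators to Milnor's problem
\item[\S~2.] A Lie algebra made of sixteen triangles and one quadrangle
\item[\S~3.] The quadrangle keeps a cocycle away from the weight $1/3$
\item[\S~4.] Auxiliary generators
\item[\S~5.] What the module has to contain
\item[\S~6.] There is no room for anything else
\item[\S~7.] The triangles force the weight $1/3$
\item[]\hspace*{-8mm}Appendix A1. Four facts from linear algebra
\item[]\hspace*{-8mm}Appendix A2. Integer structure constants
\end{enumerate}

\section{From classical $r$-matrices to $\OO$-operators to Milnor's problem}

In this Section we pass from the classical Yang--Baxter equation to an existence problem for Lie algebras, and state the answer. All vector spaces are finite-dimensional, and all fields have characteristic zero. The proof of the main Theorem uses only linear algebra, transcendence degree, and Chevalley's theorem on constructible sets.

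Let $\G$ be a Lie algebra and $\mathcal U$ a $\G$-module. Kupershmidt [15] calls a linear map $\OO:\mathcal U\to\G$ an {\it $\OO$-operator} if
\[
\OO(\OO(u).v-\OO(v).u)=[\OO(u),\OO(v)],\qquad\forall\;u,v\in\mathcal U. \tag{1.1}
\]
The skewsymmetric $\OO$-operators on the coadjoint module are the classical $r$-matrices. By Drinfel'd's theorem ([15], Theorem 2.4), their images are the Lie algebras with a nondegenerate 2-cocycle. Which Lie algebras are the images of general $\OO$-operators? When $\OO$ is invertible, equation (1.1) says that $q=\OO^{-1}$ is a 1-cocycle:
\[
q([x,y])=x.q(y)-y.q(x). \tag{1.2}
\]
This leads to the following known reformulations (see [15], Appendix A2, and [2]).

\st{Proposition 1.3}{The following properties of $\G$ are equivalent:

{\rm (a)} $\G$ is the image of an $\OO$-operator;

{\rm (b)} $\G$ has a bijective 1-cocycle with values in some module;

{\rm (c)} $[x,y]=xy-yx$ for a quasiassociative multiplication on $\G$, that is, one for which $(xy)z-x(yz)$ is symmetric in $x,y$;

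{\rm (d)} $\G$ has a phase space: the canonical symplectic form on $\G\oplus\G^*$ is a 2-cocycle on some semidirect sum $\G\ltimes\G^*$.}

\pf If $\OO$ is onto $\G$, then its kernel is a submodule by (1.1). Factoring it out and inverting, we get (b). Given (b), put $xy=q^{-1}(x.q(y))$. Given (c), the identity map is an $\OO$-operator for the action by left multiplications. The equivalence of (c) and (d) is Proposition A2.3 of [15]. \epf

Over $\mathbb R$, a multiplication as in (c) is the same thing as a left-invariant affine structure on the Lie group, so we call these Lie algebras {\it affine}. Scheuneman [18] proved that all nilpotent Lie algebras of class at most 3 are affine. Milnor [16] asked whether every solvable Lie group has a complete left-invariant affine structure. Benoist [3] found a nilpotent Lie algebra which is not affine, and further ones were found by Burde and Grunewald [7] and by Burde [5,~6]. These are all filiform, of class at least 9. In class 4, affine structures were constructed for a large family by Dekimpe and Hartl [9], and for all algebras with three generators by Dekimpe, Igodt and Pouseele [10]. The general case is recorded as open in [1]. We show that the answer is negative, with room to spare.

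\st{Theorem 1.4}{There are nilpotent Lie algebras $\G$ of class 4, with integer structure constants and of arbitrarily large dimension $n$, with the following property. Over any field of characteristic zero, if $q:\G\to V$ is an injective 1-cocycle, then $\dim V>n+n^{2/3}$. In particular, $\G$ is not affine, and neither is any Lie algebra of dimension at most $n+n^{2/3}$ containing it.}

\st{Corollary 1.5}{{\rm (a)} All nilpotent Lie algebras of class $c$ are affine if and only if $c\le3$.

{\rm (b)} There is a finitely generated torsion-free nilpotent group of class 4 which is not the fundamental group of any compact complete affine manifold.}

\pf (a) For $c\le3$ this is Scheuneman's theorem. For $c\ge4$, take the direct sum of $\G$ and a filiform algebra of dimension $c+1\le n^{2/3}$.

(b) By Malcev's theorems, the simply connected group of $\G\otimes\mathbb R$ has a lattice and is determined by it. By [11], Theorem A, a compact complete affine manifold with nilpotent fundamental group is the quotient, by a lattice, of a simply connected nilpotent Lie group with a left-invariant affine structure. \epf

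The proof of Theorem 1.4 occupies the rest of the paper. Here is the idea. A positively graded Lie algebra has a bijective cocycle, the grading derivation. If a central element is a commutator of three generators of degree one, then each generator carries $1/3$ of its weight; if it is a commutator of four, each carries $1/4$. We make the same central elements into commutators of both kinds. An arbitrary cocycle has no weights, but it does have a linear map $\theta$ which stands in for them. We measure the distance from $\theta$ to $1/3$ by a rank, $\eta$. The fourfold commutators show that $\eta$ is large (\S\S~3,~4). The threefold ones, together with the bound on $\dim V$, then show that $\eta\le\eta/2$ (\S\S~5--7).

\rem{Remark 1.6} Inconsistent systems of weights are familiar from singularities which are not quasihomogeneous [17] and from Greechie's lattices without states [12]. The use of algebraically independent coefficients to prove lower bounds is standard in algebraic complexity [8].

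\section{A Lie algebra made of sixteen triangles and one quadrangle}

Fix an integer $D\ge2$; it will be chosen at the end of \S~7. Let $w=2^{100\nu}$, where $\nu$ is a large integer, and put
\[
N=w^{1.9},\quad L=w^{1.95},\quad m=w^{0.99},\qquad N_{16}=N,\quad N_t=DN_{t+1}^2/N\quad(1\le t\le15). \tag{2.1}
\]
Thus $N_t\ge DN_{t+1}$, and $N_t/N$ depends only on $D$ and $t$. We also put $N_{17}=0$.

The symbols $O(\cdot)$ and $o(\cdot)$ refer to $w\to\infty$ with $D$ fixed, and {\it may depend on $D$}. The letter $C$ denotes absolute constants, which {\it do not depend on $D$}. None of them depends on the cocycle considered below.

We call the numbers $t=1,\dots,16$ {\it types}. For $j=1,2,3,4$, let $z_j,z_{j+4},z_{j+8},z_{j+12}$ be the vectors $(1,0),(1,1),(1,2),(1,3)$ in a plane $\Pi_j$. Regard all of them as elements of the 7-dimensional space
\[
Z_0=(\Pi_1\oplus\Pi_2\oplus\Pi_3\oplus\Pi_4)/(z_1+z_2+z_3+z_4).
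\]
No two of the $z_t$ are proportional. A {\it triangle} is a set of three types from the same plane, with a fixed cyclic order. For each of the 16 triangles we fix a relation $\sum n_tz_t=0$ among its three vectors, with nonzero integers $n_t$. The {\it quadrangle} is the cyclically ordered set $(1,2,3,4)$; when $j$ runs over it, $j+1$ means the next vertex.

Let $E$ be the regular representation of the group $\Gamma=(\mathbb Z/2)^{100\nu}$. It has a basis of $w$ eigenvectors $e$, one for each character. A {\it coordinate subspace} is one spanned by some of them. A {\it label} is a pair $i=(g,\pm)$ with $g\in\Gamma$, and $E_i$ is the corresponding eigenspace of $g$. The opposite label is $\bar\imath=(g,\mp)$, so that $E=E_i\oplus E_{\bar\imath}$. The symbol $\av$ denotes the average over labels.

Let $X_t$ be a space with a basis $B_t$ of $N_t$ vectors. Give each $a\in B_t$ a label $i(a)$, using all labels equally often. Write $E_a=E_{i(a)}$, and let $(\xi_a)$ be the dual basis. Put
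\[
W_t=\bigoplus_{a\in B_t}\xi_a\otimes E_a\subset\Hom(X_t,E),\qquad \dim W_t=wN_t/2. \tag{2.2}
\]
By {\it halves} of $B_t$ we mean two complementary subsets of equal size, each containing all labels equally often. For $j$ in the quadrangle, choose a subset $\bar B_j\subset B_j$ consisting of $m/2$ pairs with opposite labels. Let $\bar X_j$ be its span and $x\mapsto\bar x$ the coordinate projection $X_j\to\bar X_j$. Finally, let $Y$ be a space with a basis of $L$ vectors.

The structure constants are the coordinates of the following vectors:
\[
\begin{array}{ll}
\beta(y;a,b)=\beta(y;b,a)\in E_a\cap E_b, & y\mbox{ a basis vector of }Y,\ a,b\mbox{ in the same }B_t;\\[1mm]
\gamma(a,b,c)\in E_a\cap E_b\cap E_c, & a,b,c\mbox{ basis vectors whose types form a triangle};\\[1mm]
\delta(a_1,a_2,a_3,a_4)\in\bigcap_jE_{a_j}, & a_j\in\bar B_j.
\end{array} \tag{2.3}
\]
We extend $\beta,\gamma,\delta$ to multilinear maps, $\delta$ by means of the projections $x\mapsto\bar x$. The arguments of $\gamma$ and $\delta$ are told apart by their types and may be written in any order. Since each $e$ lies in $E_a$ for exactly half of the $a\in\bar B_j$, the map $\delta$ has $w(m/2)^4$ coordinates.

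Now set $X=\bigoplus X_t$, $P=\bigoplus_j\bar X_j\otimes\bar X_{j+1}$, $W=\bigoplus W_t$, $Z=Z_0\otimes E$, and
\[
\G=Y\oplus X\oplus P\oplus W\oplus Z. \tag{2.4}
\]
For $y\in Y$, $x_t\in X_t$, $\varphi\in W_t$, define
\begin{align}
&[x_t,\varphi]=z_t\otimes\varphi(x_t), \tag{2.5a}\\
&[y,x_t]=\beta(y;x_t,\cdot\,)\in W_t, \tag{2.5b}\\
&\mbox{the $W_t$-component of }[x_{t'},x_{t''}]\mbox{ is }n_t\,\gamma(\,\cdot\,,x_{t'},x_{t''}), \tag{2.5c}
\end{align}
where $(t,t',t'')$ is any cyclic rotation of any triangle. For $j$ in the quadrangle, define
\begin{align}
&[x_j,x_{j+1}]=\bar x_j\otimes\bar x_{j+1}, \tag{2.5d}\\
&[x_{j+1},\bar x_{j+2}\otimes\bar x_{j+3}]=[\bar x_{j+1}\otimes\bar x_{j+2},x_{j+3}]=\delta(\,\cdot\,,x_{j+1},x_{j+2},x_{j+3})\in W_j, \tag{2.5e}\\
&[\bar x_j\otimes\bar x_{j+1},\bar x_{j+2}\otimes\bar x_{j+3}]=(z_j+z_{j+1})\otimes\delta(x_1,x_2,x_3,x_4). \tag{2.5f}
\end{align}
All brackets and components not given by these formulae and skewsymmetry are zero. Formula (2.5f) is skewsymmetric because $z_1+z_2+z_3+z_4=0$.

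\st{Proposition 2.6}{$\G$ is a nilpotent Lie algebra. Its class is 4 if $\delta\ne0$.}

\pf Give $X\oplus Y$, $P$, $W$, $Z$ the degrees $1,2,3,4$. A bracket has degree at least the sum of the degrees of its arguments, so only two kinds of triples need to be checked.

For three elements of degree 1, the sum $[u,[u',u'']]+\mbox{c.p.}$ has nonzero terms in three cases only. For $y$ and two elements of $X_t$, it vanishes by the symmetry of $\beta$. For a triangle it is $\sum n_tz_t\otimes\gamma=0$. For three consecutive vertices of the quadrangle it vanishes by (2.5e).

For two elements of degree 1 and $p=\bar x_{j+2}\otimes\bar x_{j+3}$, the only case with nonzero terms is
\[
[x_j,[x_{j+1},p]]-[x_{j+1},[x_j,p]]=z_j\otimes\delta+z_{j+1}\otimes\delta=[[x_j,x_{j+1}],p].
\]
Finally, $[x_1,[x_2,[x_3,x_4]]]=z_1\otimes\delta$. \epf

For large $w$ we have
\[
\dim\G=O(w^{2.9}),\qquad \dim\G+(\dim\G)^{2/3}\le\dim W+s,\qquad\mbox{where }s:=6m^2. \tag{2.7}
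\]
In Appendix A2 we deduce Theorem 1.4 from the following statement.

\st{Theorem 2.8}{Let $D$ be large enough, and then $w$ large enough. If the structure constants (2.3) are complex numbers algebraically independent over $\mathbb Q$, then there is no injective 1-cocycle $q:\G\to V$ over $\mathbb C$ with $\dim V\le\dim W+s$.}

From here to the end of \S~7 we suppose that there is such a cocycle.

\section{The quadrangle keeps a cocycle away from the weight $1/3$}

Choose a linear map $f:V\to Z$ such that $fq$ is the identity on $Z$, and write
\[
\wrd{u_1u_2\cdots u_r}=f(u_1.u_2.\cdots u_{r-1}.q(u_r)),\qquad u_1,\dots,u_r\in\G. \tag{3.1}
\]
By (1.2), this defines a linear map on the augmentation ideal of the enveloping algebra of $\G$. Define maps $A$ from $V$, and $\ell,\theta,\varepsilon$ from $W$, into $\Hom(X\oplus Y,Z)$ by
\[
A(v)(u)=f(u.v),\qquad\ell(\varphi)(u)=[u,\varphi],\qquad\theta(\varphi)(u)=-\wrd{\varphi u},\qquad\varepsilon=\theta-\tfrac13\ell. \tag{3.2}
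\]
Since $\wrd{u\varphi}-\wrd{\varphi u}=[u,\varphi]$, we have
\[
Aq=\ell-\theta=\tfrac23\ell-\varepsilon\quad\mbox{on }W. \tag{3.3}
\]
Since $q(W)$ has codimension at most $s$ in $V$,
\[
A(V)=(\tfrac23\ell-\varepsilon)(W)+\Omega_0,\qquad\dim\Omega_0\le s. \tag{3.4}
\]
A subscript, as in $A_X$ or $\varepsilon_{X_t}$, means that the argument $u$ is restricted to that subspace. Put
\[
\Omega=A_X(V)\subset X^*\otimes Z,\qquad\Delta=\rk\varepsilon+s,\qquad\eta=\max_t\frac{\rk\varepsilon_{X_t}+s}{N_t}. \tag{3.5}
\]
We shall constantly use the fact that a word $\wrd{xu_2\cdots u_r}$ with $r\ge2$, as a function of its first letter $x\in X$, belongs to $\Omega$.

The triangles and the quadrangle are handled by the same calculation. Consider multilinear forms in variables $x_1,\dots,x_r$. Suppose that for each $j$ we are given a space $\Lambda_j$ of $Z$-valued linear forms in $x_j$. With respect to a fixed rational basis of $Z_0$, each such form has seven $E$-valued components. The {\it error space} $\mathcal R$ is spanned by the products of these components with arbitrary scalar multilinear forms in the other variables. We write $\equiv$ for congruence modulo $\mathcal R$, or modulo $Z_0\otimes\mathcal R$ for $Z$-valued forms.

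\st{Lemma 3.6}{Let $\zeta_1,\dots,\zeta_r\in Z_0$ have sum zero, any $r-1$ of them being independent. Suppose that $Z$-valued forms $M_{jk}$, $j\ne k$, and $E$-valued forms $\mu_{jk},\tau_j,\omega$ satisfy
\[
M_{jk}\equiv\zeta_j\otimes\mu_{jk},\qquad\sum_kM_{jk}\equiv\zeta_j\otimes(\omega-\tau_j),\qquad\sum_jM_{jk}\equiv-\zeta_k\otimes\tau_k.
\]
Then $\tau_1+\dots+\tau_r\equiv\omega$.}

\pf As $-\zeta_k=\sum_{j\ne k}\zeta_j$, the third relation gives $\mu_{jk}\equiv\tau_k$. Substitute this into the second. \epf

\st{Proposition 3.7}{$\Delta\ge wm/900$.}

\pf Let $x_j\in\bar X_j$, and let $\Lambda_j$ be the restriction of $\varepsilon(W)+\Omega_0$ to $\bar X_j$; then $\dim\Lambda_j\le\Delta$. By (3.4), any word in $x_1,\dots,x_4$ beginning with $x_j$ is congruent to a form with values in $z_j\otimes E$. Put
\[
M_{14}=\wrd{x_1x_2x_3x_4},\quad M_{13}=-\wrd{x_1x_2x_4x_3},\quad M_{12}=\wrd{x_1x_4x_3x_2},\quad Q_1=\wrd{x_1x_3x_2x_4},
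\]
and $\varphi_1=[x_2,[x_3,x_4]]$. Define the other $M_{jk}$, $Q_j$, $\varphi_j$ by cyclic permutation. Since $x_j$ commutes with $x_{j+2}$, expansion of the commutators gives
\[
\wrd{x_j\varphi_j}=\sum_kM_{jk}-Q_j,\qquad\wrd{\varphi_kx_k}=\sum_jM_{jk}-Q_{k+1},\qquad Q_j=Q_{j+2}.
\]
The last equality implies $Q_j\equiv0$, because $z_j$ and $z_{j+2}$ are independent. By (3.2) and (3.3),
\[
\wrd{x_j\varphi_j}\equiv\tfrac23z_j\otimes\delta,\qquad\wrd{\varphi_kx_k}\equiv-\tfrac13z_k\otimes\delta.
\]
Lemma 3.6 now gives $\frac43\delta\equiv\delta$. Thus $\delta$ is a sum of at most $28\Delta$ products of an $E$-valued linear form and a scalar trilinear form. Comparing transcendence degrees, we get
\[
wm^4/16\le28\Delta(wm+m^3)\le56\Delta m^3.
\]
\epf

\section{Auxiliary generators}

The generators $Y$ are there to supply many more structure constants than are needed to describe $\varepsilon$. The matrix of $\varepsilon$ is a product of two matrices with inner size at most $\Delta$, and $\Omega_0$ is spanned by at most $\Delta$ vectors. Hence $\varepsilon$, $\theta$ and the subspace $A(V)$ are defined over a field $K\subset\mathbb C$ generated by $O(\Delta wL)$ numbers. Lemma A1.1 gives:

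\st{Lemma 4.1}{If a linear map defined over $K$ sends the vector of structure constants into a subspace defined over $K$, then its rank modulo that subspace is $O(\Delta wL)$.}

The basic relation involving $Y$ is
\[
\theta([y,x])(x')=\wrd{xyx'}-\wrd{yxx'},\qquad x,x'\in X,\ y\in Y. \tag{4.2}
\]
The first term on the right, as a function of $x$, lies in $\Omega$. The second, as a function of $y$, lies in $A_Y(V)$, which has dimension at most $\Delta$ by (3.4).

\st{Proposition 4.3}{$\Delta=O(N\eta)$.}

\pf By (3.5), $\rk\varepsilon_X+s=O(N\eta)$, so we have to estimate $\rk\varepsilon_Y$. Let $p:X^*\otimes Z\to W$ be a left inverse of $\frac23\ell_X$ defined over $\mathbb Q$. By (3.3), the map $A_Y+\varepsilon_YpA_X$ vanishes on $q(\ker\varepsilon_X)$. Its image therefore has dimension $O(N\eta)$, and it is defined over $K$.

Since $\ell([y,x])(x')=\ell([y,x'])(x)$, formula (4.2) shows that the tensor
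\[
(y,x')\mapsto A_X(y.q(x'))-\tfrac13\ell_X([y,x'])
\]
lies in a subspace defined over $K$ of dimension $O(LN^2\eta+\Delta N^2)$. Apply $\varepsilon_Yp$ and use the previous paragraph. We find that the same is true of the tensor
\[
(y,x')\mapsto A_Y(y.q(x'))+\tfrac12\varepsilon_Y([y,x']).
\]
But $A_Y(y.q(x'))(y')=\wrd{y'yx'}$ is symmetric in $y,y'$. By Lemma 4.1, the linear map
\[
\beta\mapsto\Big((y,y',x')\mapsto\varepsilon(\beta(y;x',\cdot))(y')-\varepsilon(\beta(y';x',\cdot))(y)\Big) \tag{4.4}
\]
has rank $O(LN^2\eta+\Delta N^2+\Delta wL)=O(LN^2\eta)+o(LN\Delta)$.

To bound this rank from below, split each $B_t$ into halves and the basis of $Y$ into two equal parts. This cuts $\varepsilon_Y$ into 64 blocks. Take a block of largest rank, say $W'\to\Hom(Y'',Z)$, where $Y=Y'\oplus Y''$, $B_t=B'\sqcup B''$ and $W'=\bigoplus_{a\in B'}\xi_a\otimes E_a$. Let $\beta(y;b,a)$ vanish unless $y\in Y'$ and one of $a,b$ lies in each of $B',B''$. For basis vectors $y\in Y'$ and $b\in B''$, the elements $\beta(y;b,\cdot)$ then range independently over $W'\cap\Hom(X_t,E_b)$. Two such spaces with opposite labels span $W'$. Evaluating (4.4) at $y'\in Y''$, we see that its rank is at least $(L/2)(N_t/4)\rk\varepsilon_Y/64$.

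Thus $\rk\varepsilon_Y=O(N\eta)+o(\Delta)$. \epf

Propositions 3.7 and 4.3, and the trivial bound $\rk\varepsilon_{X_t}\le7wN_t$, give
\[
s=o(N\eta),\qquad w^{0.09}=O(\eta),\qquad\eta=O(w). \tag{4.5}
\]

\section{What the module has to contain}

If the last term of (4.2) were absent and $\beta$ were arbitrary, then, roughly, every value of $\theta$ on $W_t\cap\Hom(X_t,E_a)$ would appear in $\Omega$ multiplied by $\xi_a$. In this Section we prove such a statement with an error $o(N\eta)$.

Fix a type $t$. Identify $E$ with $z_t\otimes E\subset Z$, and hence $W_t$ with $\ell(W_t)$, and write $\theta$ for $\theta_X$. For a coordinate subspace $J\subset E$ put $W(J)=W_t\cap\Hom(X_t,J)$; it has dimension $(N_t/2)\dim J$. For any two subspaces put $[F:F']=\dim(F+F')/F'$. For $U\subset W_t$ and $F\subset Z$, let
\[
|U|_F=\mbox{the rank of }\theta:U\to X^*\otimes(Z/F).
\]
Clearly $|U+U'|_F\le|U|_F+|U'|_F$ and $|U|_{F\cap F'}\le|U|_F+|U|_{F'}$. The rank of $\ell$ on $W(J)$ modulo $F$ is $\sum_a[J\cap E_a:F]$. Pairing opposite labels and using (3.5), we get
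\[
|W(J)|_F\ge(N_t/2)[J:F]-N_t\eta. \tag{5.1}
\]
For $\kappa>0$, let $\core_\kappa U$ be the largest subspace $H\subset Z$ minimizing $|U|_H+\kappa\dim H$. By Lemma A1.3 it exists, and it grows when $U$ grows or $\kappa$ decreases. By the same Lemma, if $H=\core_\kappa U$ and $U^\circ=\{\varphi\in U:\theta(\varphi)\in X^*\otimes H\}$, then
\[
|U|_F\ge|U^\circ|_F\ge\kappa[H:F]\qquad\mbox{for all }F\subset Z. \tag{5.2}
\]

\st{Proposition 5.3}{There is $\kappa\le N$ such that the spaces
\[
\Theta_i=\core_\kappa W(E_i),\qquad T_t=\bigoplus_{a\in B_t}\xi_a\otimes\Theta_{i(a)}
\]
have the following properties:
\[
{\rm(a)}\ \av|W(E_i)|_{\Theta_i}=o(\kappa\eta);\qquad{\rm(b)}\ [T_t:\Omega]=o(N\eta);\qquad{\rm(c)}\ \dim T_t\ge\dim W_t-3N_t\eta.
\]}

\pf We proceed in six steps.

\step{Step 1: removing $Y$.} The possible values of $\beta(y;\cdot,\cdot)$ on $X_t$ form the space spanned by the symmetric products $\xi_a\xi_b\otimes e$, $e\in E_a\cap E_b$. Let $\Phi$ be the linear map sending such a value to the form $(x,x')\mapsto\theta(\beta(y;x,\cdot))(x')$. We regard this form as an element of $(X^*\otimes Z)\otimes X^*$, keeping the factor $Z$ with the variable $x$. For $\varphi=\sum_e\varphi_e\otimes e\in W(E_a)$,
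\[
\Phi\Big(\sum_e\xi_a\varphi_e\otimes e\Big)=\xi_a\otimes\theta(\varphi)+\sum_e\varphi_e\otimes\theta(\xi_a\otimes e). \tag{5.4}
\]
We call the last sum the {\it companion term}.

By (4.2), the tensor $\theta([y,x])(x')$ lies in $\mathcal N\otimes X^*$, where $\mathcal N=Y^*\otimes\Omega+A_Y(V)\otimes X^*$. By Lemma 4.1, the direct sum of $L$ copies of $\Phi$ has rank $O(\Delta wL)$ modulo $\mathcal N\otimes X^*$. Regard $\mathcal N$ as a subspace of the sum of $L$ copies of $X^*\otimes Z$. Its leading spaces (see Lemma A1.2) contain $\Omega$, and their dimensions exceed $\dim\Omega$ by at most $\Delta\dim X$ in total. By Lemma A1.2 and Proposition 4.3, one of them, $\Omega^+$, satisfies
\[
[\Omega^+:\Omega]=O(\Delta N/L)=o(N\eta),\qquad\rk(\Phi\bmod\Omega^+\otimes X^*)=O(wN\eta). \tag{5.5}
\]

We shall use this as follows. Let $\Omega_1\supset\Omega^+$. For $a$ in a subset of $B_t$, let $U_a\subset W(E_a)$ and $\theta(U_a)\subset X^*\otimes H_a$. Suppose that the companion terms of all $\varphi\in U_a$, for all these $a$, span a space of dimension at most $\rho$ modulo $\Omega_1\otimes X^*$. Let $F_a\subset H_a$ be the leading spaces of $\Omega_1\cap\bigoplus\xi_a\otimes H_a$. Then (5.4), (5.5) and Lemma A1.2 give
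\[
\sum_a|U_a|_{F_a}\le\rho+O(wN\eta). \tag{5.6a}
\]
In particular, if $|U_a|_F\ge\kappa'[H_a:F]$ for all $a$ and $F$, then
\[
\kappa'\,\Big[\bigoplus_a\xi_a\otimes H_a:\Omega_1\Big]\le\rho+O(wN\eta). \tag{5.6b}
\]

\step{Step 2: a first bound on the values of $\theta$.} We claim that for {\it every} label $i$ there is a space $F_i\supset E_i$ with
\[
[F_i:E_i]=O(\eta),\qquad|W(E_i)|_{F_i}=O(w\eta). \tag{5.7}
\]
Split $B_t$ into halves $B',B''$. Let $\Omega_1$ be the sum of $\Omega^+$, $W_t$, and the space of all maps $X\to Z$ vanishing on $B'$. For $a\in B'$ take $H_a=Z$, and let $U_a$ be the part of $W(E_a)$ supported on $B''$. Then $\rho=0$. The leading spaces $F_a$ contain $E_a$, and $\sum_a[F_a:E_a]=O(N\eta)$ by (3.4), (3.5) and (5.5). By (5.6a), the mean of $w[F_a:E_a]+|U_a|_{F_a}$ over $B'$ is $O(w\eta)$.

For each label choose the $a\in B'$ with that label for which this quantity is least. Do the same with the halves exchanged, and add the two spaces. This gives spaces $F_i'\supset E_i$ satisfying (5.7) on average. For $i=(g,\sigma)$ and any $h\in\Gamma$,
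\[
E_i=\sum_{\tau=\pm}E_{(h,\tau)}\cap E_{(gh,\sigma\tau)}.
\]
Define $F_i$ by the same formula, with $F'$ in place of $E$. Averaging over $h$, we see that some $h$ gives (5.7).

\step{Step 3: a few basis vectors produce nearly all the values.} Put $\kappa_0=w\log w$. For $S\subset B_t$, let $U_i(S)$ be the part of $W(E_i)$ supported on $S$, and let $H_i(S)=\core_{\kappa_0}U_i(S)$. We claim that there is an $S$ with
\[
|S|=O(w\log^3w),\qquad R(S):=\av|W(E_i)|_{H_i(S)}\le N\eta/\log w. \tag{5.8}
\]
Let $h_i(S)=|U_i(S)|_{H_i(S)}+\kappa_0\dim H_i(S)$ be the minimum defining the core, and put
\[
\Psi(S)=\av\big(h_i(S)+w\dim H_i(S)\big),\qquad u(S)=\av[E_i:H_i(S)].
\]
Both $h_i$ and $H_i$ increase with $S$. Comparison with $F_i$ gives $h_i\le\kappa_0\dim E_i+O(\kappa_0\eta)$. Since $\av\dim E_i=w/2$, there is a number $\Psi^*=(\kappa_0+w)w/2+O(\kappa_0\eta)$, independent of $S$, such that
\[
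0\le\Psi^*-\Psi(S)=O(\kappa_0(u+\eta)),\qquad\av|U_i(S)|_{H_i(S)}=O(\kappa_0(u+\eta)). \tag{5.9}
\]

Add one vector $a$ to $S$, keeping the subspace $H_i(S)$ fixed. The rank $|U_i|_{H_i(S)}$ increases by at most the increase of $h_i+w\dim H_i$. Indeed, if the core does not change, the two increases are equal; if it does, the second is at least $w$, while the first is at most $w$. Adding all the vectors of $B_t$ increases a rank by at most the sum of the separate increases. Therefore
\[
R(S)\le\av|U_i(S)|_{H_i(S)}+\sum_{a\notin S}\big(\Psi(S\cup\{a\})-\Psi(S)\big).
\]

Suppose that $R(S)>N\eta/\log w$. Then (5.1) gives $u+\eta=O(R\log w/N)$, and by (5.9) the first term on the right is $o(R)$. So some $a$ increases $\Psi$ by at least $R/(2N_t)$. This increase is at least 1 by (4.5). By (5.9), it is also at least the fraction $1/O(\kappa_0\log w)$ of $\Psi^*-\Psi$. Starting from the empty set, with $\Psi^*=O(w^3)$, we can repeat this only $O(\kappa_0\log^2w)$ times. This proves (5.8). Fix such an $S$, and write $H_i=H_i(S)$.

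\step{Step 4: these values appear in $\Omega^+$, up to terms supported on $S$.} Put
\[
I=\bigoplus_{b\in S}\xi_b\otimes F_{i(b)}.
\]
Apply (5.6b) with $\Omega_1=\Omega^++I$, $U_a=U_{i(a)}(S)^\circ$, $H_a=H_{i(a)}$ and $\kappa'=\kappa_0$. The companion terms lie in $\bigoplus_{b\in S}\xi_b\otimes\theta(W(E_b))$, so that $\rho=O(|S|w\eta)$ by (5.7). We get
\[
\Big[\bigoplus_a\xi_a\otimes H_{i(a)}:\Omega^++I\Big]=O(N\eta/\log w). \tag{5.10}
\]

\step{Step 5: the terms supported on $S$ are negligible.} We claim that
\[
[I:\Omega^+]=o(N\eta). \tag{5.11}
\]
If $\eta\ge w^{0.11}$, this is clear, since $\dim I=O(w^2\log^3w)$. So let $\eta<w^{0.11}$.

A subgroup of $\Gamma$ of order $w^{0.8}$ splits $E$ into $w^{0.8}$ joint eigenspaces $J$ of dimension $w^{0.2}$. Each $J$ is an intersection of $O(\log w)$ spaces $E_i$. The intersection $F_J$ of the corresponding spaces $F_i$ satisfies
\[
[F_J:J]=O(\eta\log w),\qquad\dim F_J=O(w^{0.2}),\qquad|W(J)|_{F_J}=O(w\eta\log w).
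\]
Let $U_{iJ}=\{\varphi\in W(J\cap E_i):\theta(\varphi)\in X^*\otimes F_J\}$ and $H_{iJ}=\core_{N_t/4}U_{iJ}$. Then $H_{iJ}\subset F_J$ by (5.2). Put $v=[J\cap E_i:H_{iJ}]$. Using (5.1) on the left, and comparing the core with $H_{iJ}+F_J\cap F_i$ on the right, we find
\[
(N_t/2)\,v-O(N\eta)\le|U_{iJ}|_{H_{iJ}}\le(N_t/4)\,v+O(N\eta\log w).
\]
Hence $v=O(\eta\log w)$, and so $[F_i:\sum_JH_{iJ}]=O(w^{0.8}\eta\log w)$ for every $i$.

Let $M_J=\bigoplus_a\xi_a\otimes H_{i(a)J}$ and $r=\min([M_J:\Omega^+],w^{1.2})$. Choose $\Omega_1\supset\Omega^+$ of codimension $r$ in $X^*\otimes Z$ with $[M_J:\Omega_1]=r$. The space
\[
\Xi=\{\xi\in X^*:\xi\otimes F_J\subset\Omega_1\}
\]
has codimension at most $r\dim F_J$. Therefore $U_a=U^\circ_{i(a)J}\cap(\Xi\otimes J)$ has codimension $O(w^{1.6})=o(N)$ in $U^\circ_{i(a)J}$. By (5.2),
\[
|U_a|_F\ge(N_t/8)[H_{i(a)J}:F]\qquad\mbox{for all }F.
\]
The companion terms lie in $\Xi\otimes\theta(W(J))$, so that $\rho=O(Nw\eta\log w)$. Now (5.6b) gives $r=O(w\eta\log w)$. This is less than $w^{1.2}$, whence $r=[M_J:\Omega^+]$. Finally,
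\[
[I:\Omega^+]\le\sum_J[M_J:\Omega^+]+\sum_{b\in S}\Big[F_{i(b)}:\sum_JH_{i(b)J}\Big]=O(w^{1.8}\eta\log^4w),
\]
which proves (5.11).

\step{Step 6: the choice of $\kappa$.} Let $k=\lfloor\sqrt{\log\log w}\rfloor$, so that $k\to\infty$ and $k^{k+1}=o(\log w)$. For $1\le l\le k+1$ put $\kappa_l=N/k^l$ and $\Theta_i^l=\core_{\kappa_l}W(E_i)$. These spaces increase with $l$. By (5.2) and (5.7), $[\Theta_i^l:F_i]=o(\eta)$. Comparison of the core with $\Theta_i^l+F_i$ gives
\[
|W(E_i)|_{\Theta_i^l}\le\kappa_l\big([E_i:\Theta_i^l]+O(\eta)\big).
\]
As $\kappa_l=o(N)$, this and (5.1) imply
\[
[E_i:\Theta_i^l]\le3\eta,\qquad|W(E_i)|_{\Theta_i^l}=O(\kappa_l\eta).
\]
So all the numbers $\dim\Theta_i^l$ are within $O(\eta)$ of $\dim E_i$, and for some $l\le k$ we have $\av[\Theta_i^{l+1}:\Theta_i^l]=O(\eta/k)$. Take $\kappa=\kappa_l$.

Property (c) follows from $[E_i:\Theta_i]\le3\eta$. Comparing the core $\Theta_i^l$ with $\Theta_i^{l+1}$, we get
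\[
\av|W(E_i)|_{\Theta_i}\le O(\kappa_{l+1}\eta)+O(\kappa_l\eta/k)=o(\kappa\eta),
\]
which is (a). By (5.2) and (5.8), $\av[\Theta_i:H_i]\le R(S)/\kappa=o(\eta)$. Together with (5.5), (5.10) and (5.11), this gives (b). \epf

\section{There is no room for anything else}

We now use the bound on $\dim V$. First we treat one type, keeping the notation of \S~5. Put $\Theta=\core_\kappa W_t$; this space contains every $\Theta_i$. Since $W_t=W(E_i)+W(E_{\bar\imath})$, Proposition 5.3(a) and (5.2) give
\[
|W_t|_\Theta=o(N\eta),\qquad\av[\Theta:\Theta_i+\Theta_{\bar\imath}]=o(\eta). \tag{6.1}
\]
We write $\Omega|_{X'}$ for the space of restrictions of the elements of $\Omega$ to a subspace $X'\subset X$.

\st{Proposition 6.2}{Suppose that $\dim\Omega|_{X_t}\le\dim W_t+N_t\lambda$, with $\lambda\ge0$. Let $X'=\bigoplus_{t'>t}X_{t'}$. Then

{\rm (a)} $[\Theta:E]\le C\lambda+o(\eta)$ and $[\Omega|_{X_t}:X_t^*\otimes E]\le CN_t\lambda+o(N\eta)$;

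{\rm (b)} $\dim\Omega|_{X_t\oplus X'}-\dim\Omega|_{X'}\ge\dim W_t-CN_{t+1}\lambda-o(N\eta)$.}

\pf Call a quantity {\it small} if its average over the labels occurring in it is at most $C\lambda+o(\eta)$. Put
\[
d=\av\dim(\Theta_i\cap\Theta_{\bar\imath}),\qquad d'=\av[\Theta:E_i\cap\Theta+E_{\bar\imath}\cap\Theta].
\]
Using (6.1), we have
\[
\av\dim\Theta_i=\tfrac12(\dim\Theta+d)-o(\eta),\qquad\av\dim(E_i\cap\Theta)=\tfrac12(\dim\Theta-d'). \tag{6.3}
\]

Project $\Omega|_{X_t}$ to $X_t^*\otimes(Z/\Theta)$, and let $\Omega^\Theta$ be the kernel. The kernel contains $T_t$ up to $o(N\eta)$ dimensions, by Proposition 5.3(b). By (3.3) and (6.1), the image contains the image of $W_t$ up to $o(N\eta)$ dimensions, and the latter has dimension $\dim W_t-N_t\av\dim(E_i\cap\Theta)$. Adding the dimensions of the kernel and the image, and using (6.3), we obtain
\[
\tfrac12N_t(d+d')+[\Omega^\Theta:T_t]+[\Omega|_{X_t}:W_t+X_t^*\otimes\Theta]\le N_t\lambda+o(N\eta). \tag{6.4}
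\]
In particular, $d$ and $d'$ are small.

Next we show that
\[
[\Theta_i:E_i]\mbox{ is small}. \tag{6.5}
\]
Let $j$ be a label, and let $\varphi\in\bigoplus_a\xi_a\otimes(E_a\cap E_j\cap\Theta)$ satisfy $\theta(\varphi)\in X^*\otimes\Theta_j$. The last condition has codimension at most $|W(E_j)|_{\Theta_j}$. On $X_t$ we have
\[
\varphi=Aq(\varphi)+\theta(\varphi)\in\Omega^\Theta+X_t^*\otimes\Theta_j.
\]
By (6.4) we may replace $\Omega^\Theta$ by $T_t$ at a cost of $N_t\lambda+o(N\eta)$ dimensions. Hence
\[
[E_i\cap E_j\cap\Theta:\Theta_i+\Theta_j]\mbox{ is small}. \tag{6.6}
\]

For $i=(g,\sigma)$ and $j=(h,\tau)$, put $j'=(gh,\sigma\tau)$. Then $E_i\cap E_{j'}=E_i\cap E_j$ and $E_{\bar\imath}\cap E_{j'}=E_{\bar\imath}\cap E_{\bar\jmath}$, and the pair $(i,j')$ is uniformly distributed when $(i,j)$ is. Split $W(E_j)$ and $W(E_{j'})$ along $E_i\oplus E_{\bar\imath}$. Proposition 5.3(a) and (5.2) show that
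\[
[\Theta_j:\Theta_i+\Theta_{\bar\imath}\cap\Theta_j]\quad\mbox{and}\quad[\Theta_{j'}:\Theta_i+\Theta_{\bar\imath}\cap\Theta_{\bar\jmath}]
\]
have average $o(\eta)$. Apply (6.6) to both $(i,j)$ and $(i,j')$. We see that, up to a small dimension, $E_i\cap E_j\cap\Theta$ lies in
\[
(\Theta_i+\Theta_{\bar\imath}\cap\Theta_j)\cap(\Theta_i+\Theta_{\bar\imath}\cap\Theta_{\bar\jmath}).
\]
Modulo $\Theta_i$, this space has dimension at most $\dim(\Theta_i\cap\Theta_{\bar\imath})+\dim(\Theta_j\cap\Theta_{\bar\jmath})$, which is small. So $[E_i\cap E_j\cap\Theta:\Theta_i]$ is small.

Since $E_i$ is $\Gamma$-invariant, its intersection with $E_j\cap\Theta+E_{\bar\jmath}\cap\Theta$ is the sum of its intersections with the two summands. As $d'$ is small, it follows that $[E_i\cap\Theta:\Theta_i]$ is small. The dimensions (6.3) now give (6.5). Assertion (a) follows from (6.1), (6.5) and (6.4).

To prove (b), choose a coordinate subspace $E''$ complementary to $\Theta\cap E$ in $E$. Let $E'$ be the coordinate complement of $E''$, and let $\pi:Z\to E'$ be a projection vanishing on $E''$. On $E$ it commutes with $\Gamma$, and it is injective on $\Theta\cap E$. Consider
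\[
\psi=\pi\circ\theta_{X'}:\ W(E'')\to X'^*\otimes E'.
\]
The group $\Gamma$ acts on both sides through $E$, and they have no character in common. For $i=(g,\pm)$, the map $\psi$ sends into $X'^*\otimes E_i$ a subspace of $W(E''\cap E_i)$ of codimension at most
\[
|W(E_i)|_{\Theta_i}+[\Theta_i:E_i]\dim X'.
\]
Since $\dim X'\le2N_{t+1}$, it follows from (6.5) that the mean of $\rk(\psi g-g\psi)$ over $\Gamma$ is at most $CN_{t+1}\lambda+o(N\eta)$. By Lemma A1.4, $\rk\psi$ obeys a bound of the same form. By (6.1) and (a), so does the codimension in $W(E'')$ of the subspace
\[
U=\{\varphi\in\ker\psi:\ \theta(\varphi)\in X^*\otimes\Theta,\ \ \theta_{X'}(\varphi)\in X'^*\otimes(\Theta\cap E)\}.
\]

For $\varphi\in U$ we have $\theta_{X'}(\varphi)=0$. Hence the kernel of $\Omega|_{X_t\oplus X'}\to\Omega|_{X'}$ contains the restrictions of the vectors $Aq(\varphi)$, $\varphi\in U$, as well as $T_t\cap\Omega$. Modulo $X_t^*\otimes\Theta$ the space $T_t$ vanishes, while $Aq(\varphi)$ is congruent to $\varphi$; and $E''\cap\Theta=0$. So the kernel has dimension at least $\dim U+\dim(T_t\cap\Omega)$. It remains to add the inequalities
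\[
\dim W(E'')\ge\tfrac12N_t(w-\dim\Theta),\qquad\dim(T_t\cap\Omega)\ge\tfrac12N_t\dim\Theta-o(N\eta).
\]
\epf

The error in (b) is proportional to $N_{t+1}$, not to $N_t$. This is the reason for the sizes (2.1), and it lets us treat the types one after another.

\st{Proposition 6.7}{For every $t$, the hypothesis of Proposition 6.2 holds with $\lambda=C\eta/D$.}

\pf Let $X_{\ge t}=\bigoplus_{t'\ge t}X_{t'}$, and put
\[
e_t=\max\Big(0,\ \dim\Omega|_{X_{\ge t}}-\sum_{t'\ge t}\dim W_{t'}\Big).
\]
The elements of the spaces $T_{t'}\cap\Omega$, $t'>t$, vanish on $X_t$. By Proposition 5.3(b,c), the hypothesis of Proposition 6.2 therefore holds with
\[
N_t\lambda_t=e_t+6N_{t+1}\eta+o(N\eta).
\]
Since $N_{t+1}^2/N_t=N/D$, part (b) of that Proposition gives
\[
e_{t+1}\le e_t+CN_{t+1}\lambda_t+o(N\eta)\le Ce_t+CN\eta/D+o(N\eta).
\]
Now $e_1\le s=o(N\eta)$ by (4.5), and there are only 16 types. So $e_t\le CN\eta/D$ for all $t$ when $w$ is large. As $N_{t+1}/N_t\le1/D$, we get $\lambda_t\le C\eta/D$. \epf

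\section{The triangles force the weight $1/3$}

We drop the identification of $E$ with a subspace of $Z$. By (6.1) and Propositions 6.2(a) and 6.7, the following hold for all $t,t'$ and large $w$:
\begin{align}
&[\Omega|_{X_t}:X_t^*\otimes z_t\otimes E]\le CN_t\eta/D, \tag{7.1a}\\
&[\theta_{X_t}(W_{t'}):X_t^*\otimes z_{t'}\otimes E]\le CN_t\eta/D. \tag{7.1b}
\end{align}
If $t'\ne t$, then $\theta_{X_t}(W_{t'})\subset\Omega|_{X_t}$ by (3.3). As $z_t$ and $z_{t'}$ are independent, this space has dimension at most $CN_t\eta/D$.

Let $\varepsilon_t:W_t\to X_t^*\otimes E$ be obtained from $\varepsilon_{X_t}$ by applying a rational linear form on $Z_0$ equal to 1 at $z_t$. Extend it by zero to the other $W_{t'}$. We have shown that
\[
\rk(\varepsilon_{X_t}-z_t\otimes\varepsilon_t)\le CN_t\eta/D. \tag{7.2}
\]
Choose a space $\Lambda_t$, defined over $K$ and of dimension at most $CN_t\eta/D$, which contains the image of the map in (7.2) and satisfies $\Omega|_{X_t}\subset X_t^*\otimes z_t\otimes E+\Lambda_t$.

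Take a triangle $(t_1,t_2,t_3)$, and let $x_j\in X_{t_j}$ and $\zeta_j=n_{t_j}z_{t_j}$. Let $\mathcal R$ be the error space made from the $\Lambda_{t_j}$ as in \S~3. It is defined over $K$, and $\dim\mathcal R\le CN_{t_1}N_{t_2}N_{t_3}\eta/D$. Put
\[
M_{13}=\wrd{x_1x_2x_3},\qquad M_{12}=-\wrd{x_1x_3x_2},
\]
and define the other $M_{jk}$ by cyclic permutation. Each $M_{jk}$ is congruent to a form with values in $\zeta_j\otimes E$. Write $\varepsilon_t\gamma$ for the result of applying $\varepsilon_t$ to $\gamma$ as a function of its argument of type $t$. By (2.5c), (3.2) and (3.3),
\begin{align*}
&M_{12}+M_{13}=\wrd{x_1[x_2,x_3]}\equiv\zeta_1\otimes(\tfrac23\gamma-\varepsilon_{t_1}\gamma),\\
&M_{21}+M_{31}=\wrd{[x_2,x_3]x_1}\equiv-\zeta_1\otimes(\tfrac13\gamma+\varepsilon_{t_1}\gamma),
\end{align*}
and cyclically. This time the constants in Lemma 3.6 cancel, and we are left with
\[
(\varepsilon_{t_1}+\varepsilon_{t_2}+\varepsilon_{t_3})\gamma\in\mathcal R.
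\]
Since $\Delta wL=o(N^3\eta)$, Lemma 4.1 gives
\[
\rk(\varepsilon_{t_1}+\varepsilon_{t_2}+\varepsilon_{t_3})\le CN_{t_1}N_{t_2}N_{t_3}\eta/D \tag{7.3}
\]
on the space of all $\gamma$ allowed by (2.3) for this triangle.

Now let $t_1,\dots,t_4$ be the four types in one plane. Consider the space $\mathcal Q$ of quadrilinear maps on $X_{t_1}\times\dots\times X_{t_4}$ whose value at basis vectors $a_1,\dots,a_4$ lies in $\bigcap E_{a_j}$. Fixing one argument gives a map allowed by (2.3). So by (7.3), each of the four sums of three $\varepsilon_{t_j}$ has rank at most $CN_{t_1}N_{t_2}N_{t_3}N_{t_4}\eta/D$ on $\mathcal Q$. The same is then true of
\[
3\varepsilon_{t_1}=(\varepsilon_{t_1}+\varepsilon_{t_2}+\varepsilon_{t_3})+(\varepsilon_{t_1}+\varepsilon_{t_2}+\varepsilon_{t_4})+(\varepsilon_{t_1}+\varepsilon_{t_3}+\varepsilon_{t_4})-2(\varepsilon_{t_2}+\varepsilon_{t_3}+\varepsilon_{t_4}).
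\]

On the other hand, the rank of $\varepsilon_{t_1}$ on $\mathcal Q$ is the sum, over $a_2,a_3,a_4$, of its ranks on the spaces
\[
W_{t_1}\cap\Hom(X_{t_1},E_{a_2}\cap E_{a_3}\cap E_{a_4}).
\]
Pairing opposite labels groups these spaces into families of eight, each of which spans $W_{t_1}$. So the sum is at least $\frac18N_{t_2}N_{t_3}N_{t_4}\rk\varepsilon_{t_1}$.

Thus $\rk\varepsilon_t\le CN_t\eta/D$ for every $t$. By (7.2), (3.5) and (4.5),
\[
\eta\le C\eta/D+o(\eta). \tag{7.4}
\]
Here $C$ is an absolute constant and $\eta>0$. Choose $D>4C$, and then $w$ so large that the last term is at most $\eta/4$. This contradiction proves Theorem 2.8. \epf

\rem{Remark 7.5} The proof gives no explicit structure constants, and the dimensions are enormous. We do not know the least dimension of a non-affine Lie algebra of class 4. By (2.5f), our algebras have derived length 3, so the question for metabelian Lie algebras is not settled here.

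\section*{Appendix A1. Four facts from linear algebra}

\st{Lemma A1.1}{Let $c\in\mathbb C^M$ have coordinates algebraically independent over $\mathbb Q$, and let $K\subset\mathbb C$ be a field generated by $r$ numbers. Then $c$ satisfies at most $r$ independent linear equations with coefficients in $K$.}

\pf The transcendence degree of $K(c)$ over $K$ is at least $M-r$. \epf

Let $\mathcal N$ be a subspace of $H_1\oplus\dots\oplus H_n$. Its $a$-th {\it leading space} $\mathcal N_a\subset H_a$ consists of the $a$-th components of those elements of $\mathcal N$ whose earlier components vanish. Clearly $\sum\dim\mathcal N_a=\dim\mathcal N$.

\st{Lemma A1.2}{For linear maps $\psi_a:U_a\to H_a\otimes X^*$, the rank of $\bigoplus\psi_a$ modulo $\mathcal N\otimes X^*$ is at least the sum of the ranks of the $\psi_a$ modulo $\mathcal N_a\otimes X^*$.}

\pf Replace each $U_a$ by a complement to the kernel of $\psi_a$ modulo $\mathcal N_a\otimes X^*$. If $\sum\psi_a(u_a)\in\mathcal N\otimes X^*$, then the first nonzero $u_a$ satisfies $\psi_a(u_a)\in\mathcal N_a\otimes X^*$, which is impossible. \epf

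The cores of \S~5 are terms of a Harder--Narasimhan filtration, and the next argument is the usual one for such filtrations [13].

\st{Lemma A1.3}{There is a largest subspace minimizing $|U|_H+\kappa\dim H$. It satisfies (5.2), and it grows when $U$ grows or $\kappa$ decreases.}

\pf Let $H$ be any minimizer, and $U^\circ=U\cap\theta^{-1}(X^*\otimes H)$. We have $|U|_{H\cap F}=|U|_H+|U^\circ|_F$, so comparison of $H$ with $H\cap F$ gives (5.2). If $U_1\supset U$ and $\kappa_1\le\kappa$, then for every $F$
\[
|U_1|_F-|U_1|_{H+F}\ge|U^\circ|_F\ge\kappa_1[H:F].
\]
Hence, if $F$ is a minimizer for $(U_1,\kappa_1)$, then so is $H+F$. This gives both existence and monotonicity. \epf

The last Lemma is an instance of the principle that a uniformly almost invariant subspace is close to an invariant one; see Bergman and Lenstra [4], Wagner [19], and Kazhdan and Polishchuk [14].

\st{Lemma A1.4}{Let $U,U'$ be $\Gamma$-modules with no character in common, and let $\psi:U\to U'$ be linear. Then $\rk\psi$ is at most twice the mean of $\rk(\psi g-g\psi)$ over $g\in\Gamma$.}

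\pf Let $M\subset U\oplus U'$ be the graph of $\psi$. Put
\[
\operatorname{dist}(F,F')=[F:F']+[F':F]=2\dim(F+F')-\dim F-\dim F',
\]
and let $\chi(F)$ be the mean of $\operatorname{dist}(F,gM)$ over $\Gamma$. The function $\chi$ is $\Gamma$-invariant, and
\[
\chi(F+F')+\chi(F\cap F')\le\chi(F)+\chi(F').
\]
So the sum $M_0$ of all its minimizers is a $\Gamma$-invariant minimizer. Then $\operatorname{dist}(M_0,M)=\chi(M_0)\le\chi(M)$, and $\chi(M)$ is twice the mean in the statement.

By the assumption on characters, $M_0=M_1\oplus M_2$ with $M_1\subset U$ and $M_2\subset U'$. Now $[M:M_0]\ge\rk\psi-\dim M_2$ and $[M_0:M]\ge\dim M_2$. Hence $\operatorname{dist}(M_0,M)\ge\rk\psi$. \epf

\section*{Appendix A2. Integer structure constants}

We finish the proof of Theorem 1.4. Take $D$ and $w$ as in Theorem 2.8. By Proposition 2.6, every point of the affine space of constants (2.3) defines a Lie algebra. For each fixed $\dim V$, the existence of a module structure on $V$ and of an injective cocycle is expressed by polynomial equations and inequations with rational coefficients. By Chevalley's theorem, the complex points for which such data exist with $\dim V\le\dim W+s$ form a constructible set defined over $\mathbb Q$.

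By Theorem 2.8, this set contains no point with algebraically independent coordinates. It therefore lies in a hypersurface. Choose an integer point outside this hypersurface, with $\delta\ne0$. In an integral basis of $Z_0$, it gives a Lie algebra of class 4 with integer structure constants which has no such cocycle over $\mathbb C$.

A system of equations and inequations over $\mathbb Q$ which has no solution in $\mathbb C$ has none in any field of characteristic zero. By (2.7), this proves Theorem 1.4. \epf

\end{document}
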